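# Hodge numbers of the mirrors of complete intersections in Grassmannians and weighted projective spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Przyjalkowski and Shramov recovered one Hodge number of a Fano complete intersection in projective space from the central fibre of its Landau–Ginzburg model. We prove their formula for all smooth Fano complete intersections of dimension at least 3 in Grassmannians, and for all well formed ones in weighted projective spaces. We also recover the entire Hodge diamond, proving the stringy form of the Katzarkov–Kontsevich–Pantev conjecture for these varieties. The same argument proves the mirror duality of stringy Hodge numbers for Calabi–Yau complete intersections in Grassmannians.

## 1. Introduction

### 1.1. Previous results

Let $X$ be a smooth Fano variety of dimension $N\ge3$, with proper mirror $w\colon Y\to\mathbb A^1$ and fibres $Y_\lambda$. There are two conjectures.

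* **Component conjecture** ([GKR], [PS15]). The number $h^{1,N-1}(X)$ equals $k_Y=\sum_\lambda(\#\{\text{components of }Y_\lambda\}-1)$.
* **KKP conjecture** [KKP]. One has $f^{i,j}(Y,w)=h^{N-i,j}(X)$ for all $i,j$.

Harder [H] showed that, for tamely compactified models,
$$f^{i,j}(Y,w)=\dim\mathrm{Gr}_F^iH^{i+j}(Y,Y_\lambda)\qquad(\lambda\text{ general}).\tag{1}$$
We use (1) as the definition.

Przyjalkowski and Shramov [PS15] proved the component conjecture for complete intersections in projective space. In Remark 1.3 of that paper they asked for an extension to weighted projective spaces and Grassmannians. The strongest later results known to me are the following.

* Cheltsov and Przyjalkowski [CP] proved both conjectures for Fano threefolds.
* Harder and Lee [HL] proved an orbifold KKP conjecture for toric complete intersections given by nef partitions of reflexive polytopes, using non-proper mirrors. Wang [W] gave a stringy extension of their toric duality.
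* Qin, Sevenheck and Spacek [QSS] proved the KKP conjecture for minuscule homogeneous spaces themselves.

For Calabi–Yau varieties, Batyrev and Borisov [BB] proved Hodge number duality in the toric case. Mirrors of complete intersections in Grassmannians were proposed in [BCKS], where the threefolds were studied.

### 1.2. The mirrors

Let $X$ be a smooth Fano complete intersection of degrees $d_1,\dots,d_c$ and dimension $N\ge3$. We consider two cases.

* **(G)** $X\subset G=\mathrm{Gr}(r,n)$, with $1\le r<n$. We put $g=r(n-r)$ and $a_1=\dots=a_n=1$.
* **(W)** $X\subset\mathbb P(a_1,\dots,a_n)$ is well formed.

Put $d_0=\sum a_i-\sum_{j\ge1}d_j>0$. Choose a partition $\{1,\dots,n\}=\Pi_0\sqcup\dots\sqcup\Pi_c$ with $\sum_{i\in\Pi_j}a_i=d_j$, $1\in\Pi_0$ and $a_1=1$. In case (W) one exists, after renumbering, by [PS26, Theorem 1.3].

In case (G), take torus coordinates $x_{ij}$ with $1\le i\le r$ and $1\le j\le n-r$. Let $\theta_1,\dots,\theta_n$ be the functions
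$$x_{11},\qquad \sum_j\frac{x_{i+1,j}}{x_{ij}}\ \ (i<r),\qquad \sum_i\frac{x_{i,j+1}}{x_{ij}}\ \ (j<n-r),\qquad \frac z{x_{r,n-r}}.$$
Put $b_{ij}=x_{ij}x_{i+1,j+1}/(x_{i+1,j}x_{i,j+1})$. Then $\prod\theta_i=z\,\Phi(b)$, where
$$\Phi=\frac{\prod_{i<r}(1+b_{i1}+b_{i1}b_{i2}+\cdots)\ \prod_{j<n-r}(1+b_{1j}+b_{1j}b_{2j}+\cdots)}{\prod b_{ij}}.$$
The map $(x,z)\mapsto(b,\theta)$ is birational and preserves the logarithmic volume form up to sign. In case (W) put $\Phi=1$.

The mirror of [BCKS] in case (G), and of Givental in case (W), is the variety
$$\prod\theta_i^{a_i}=\Phi,\qquad \sum_{i\in\Pi_j}\theta_i=1\quad(j\ge1),$$
with potential $\sum_{i\in\Pi_0}\theta_i$. Define $H_j=(\sum_{i\in\Pi_j}y_i)^{d_j}/\prod_{i\in\Pi_j}y_i^{a_i}$ on the torus $\mathbb G_m^{\Pi_j}/\mathbb G_m$. Substitute $\theta_i=y_i/\sum_{k\in\Pi_j}y_k$ for $i\in\Pi_j$, $j\ge1$. The mirror becomes, birationally, the Laurent polynomial
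$$f=\sum_{i\in\Pi_0\setminus1}y_i+\frac{F}{\prod_{i\in\Pi_0\setminus1}y_i^{a_i}},\qquad F=\Phi H_1\cdots H_c,$$
on an $N$-dimensional torus $\mathbb T$. Let $\omega$ be the logarithmic volume form of $\mathbb T$. For $r=1$, $f$ is the polynomial studied in [PS15].

### 1.3. The theorem

A *Calabi–Yau model* of $f$ is a proper morphism $w\colon Y\to\mathbb A^1$, birational to $(\mathbb T,f)$, such that $Y$ is terminal and $\omega$ generates its canonical sheaf. Smooth Calabi–Yau compactifications in the sense of [PS15] are examples (see §2). Since such models may be singular, we use stringy invariants, as in [BB] and [Ba].

For smooth $V$ and proper $w\colon V\to\mathbb A^1$, put
$$E(V,w)=\sum(-1)^{i+j}f^{i,j}(V,w)u^iv^j .$$
By the blow-up formula and Bittner's presentation [Bi], $E$ extends additively to $K_0(\mathrm{Var}/\mathbb A^1)$, with $\mathbb L$ acting as $uv$.

Suppose $\sum Z_j$ is a simple normal crossing divisor on $V$, with integers $A_j\ge1$ attached. Let $Z_J$ and $Z_J^\circ$ be its closed and open strata, and put
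$$[V]_{st}=\sum_J[Z_J^\circ]\prod_{j\in J}\frac{\mathbb L-1}{\mathbb L^{A_j}-1}=\sum_J[Z_J]\prod_{j\in J}\frac{\mathbb L-\mathbb L^{A_j}}{\mathbb L^{A_j}-1}.\tag{2}$$

Now take $(V,w)$ birational to $(\mathbb T,f)$, with $\operatorname{div}\omega=\sum(A_j-1)Z_j$. We show in §2 that $A_j\ge1$. Define:

* $E_{st}(f)=E([V]_{st})$;
* $E_{st}(f=\lambda)$, for general $\lambda$, as the Hodge–Deligne realization of $[V_\lambda]_{st}$;
* $\rho_\lambda$ as the number of components of $V_\lambda$ along which $\omega$ does not vanish.

These do not depend on $V$, by the usual weak factorization argument. If $Y$ is a Calabi–Yau model, we can take $V$ to be a resolution of $Y$. Then $\rho_\lambda$ is the number of components of $Y_\lambda$, and $E_{st}(f=\lambda)$ is Batyrev's stringy $E$-function of $Y_\lambda$. If $Y$ is smooth, then $E_{st}(f)=E(Y,w)$.

**Theorem 1.** *In both cases (G) and (W), the following hold.*

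1. $E_{st}(f)=\sum(-1)^{i+j}h^{N-i,j}(X)\,u^iv^j$.
2. $\rho_0=h^{1,N-1}(X)+1$, *and* $\rho_\lambda=1$ *for* $\lambda\ne0$.
3. *If $X'\in|-K_X|$ is smooth and $\lambda$ is general, then* $E_{st}(f=\lambda)=\sum(-1)^{i+j}h^{N-1-i,j}(X')\,u^iv^j$.

*In case (G), moreover, $f$ has a Calabi–Yau model containing $\mathbb T$.*

Thus every Calabi–Yau model satisfies $k_Y=h^{1,N-1}(X)$, and every smooth one satisfies $f^{i,j}(Y,w)=h^{N-i,j}(X)$ for all $i,j$.

The theorem of [PS15] for $N\ge3$ is the case $r=1$ of part 2. The main new cases are parts 1–3 for Grassmannians, in all dimensions and codimensions, and part 2 for all weighted complete intersections. In case (W), parts 1 and 3 are proper counterparts of the toric results above and partly overlap with them. We do not claim that smooth Calabi–Yau models always exist, and the three statements do not require it.

The proof evaluates an exponential integral over $\mathbb F_q((t))$. Its main step, Theorem 5, identifies the integral for the Grassmannian with a Hall–Littlewood polynomial.

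## 2. Newton polytopes and Calabi–Yau models

**Lemma 2.** *The origin is interior to the Newton polytopes of $\Phi$, $H_j$, $F$ and $f$. In case (G) these polytopes are reflexive.*

*Proof.* For a Laurent polynomial $P$ and a real cocharacter $\nu$, put $\phi_P(\nu)=-\min_{\mathrm{Newt}(P)}\nu$.

A cocharacter $\nu$ of the $b$-torus has a unique lift $(\nu_{ij},\nu_z)$ at which all the tropicalized $\theta_i$ vanish. Then $\nu_z=\phi_\Phi(\nu)$. The array $\nu_{ij}$ is weakly increasing in rows and columns, and $0\le\nu_{ij}\le\nu_z$. Hence $\phi_\Phi(\nu)>0$ for $\nu\ne0$.

If $\phi_\Phi(\nu)\le1$, then $\nu=\int_0^1\nu^{(s)}ds$, where $\nu^{(s)}$ is the image of the array $\mathbf 1[\nu_{ij}>s]$. Tropicalizing $\prod\theta_i=z\Phi$ at this array, with $\nu_z=1$, gives $\phi_\Phi(\nu^{(s)})\le1$. So $\{\phi_\Phi\le1\}$ is a lattice polytope, which proves the lemma for $\Phi$.

The claims are clear for $H_j$, and they pass to the product $F$. If $\phi_f(\nu)\le0$, then $\nu(y_i)\ge0$ for $i\in\Pi_0\setminus1$ and $\phi_F(\nu)+\sum a_i\nu(y_i)\le0$, so $\nu=0$. In case (G), put $e_i=\nu(y_i)+1$. Then $\{\phi_f\le1\}=\{e_i\ge0,\ \phi_F+\sum e_i\le d_0\}$, which is a lattice polytope. ∎

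A divisor $Z$ over a torus has log discrepancy $A(Z)=1+\operatorname{ord}_Z\omega\ge0$, with equality only when $Z$ is toric. So each polynomial of Lemma 2 has the following property:
$$\text{it has a pole along every divisor }Z\text{ with }A(Z)=0.\tag{3}$$
In particular, $A_j\ge1$ in §1.3.

Suppose $Y\supset\mathbb T$ is a smooth Calabi–Yau compactification. Its volume form is a multiple of $y^m\omega$ for a monomial $y^m$. By (3), $y^{-m}$ is regular on $Y$, so it is locally constant on the fibres of $w$. Since $\mathrm{Newt}(f)$ has dimension at least 2, this forces $m=0$. Thus $Y$ is a Calabi–Yau model.

*Existence of a model in case (G).* Let $P$ be the Gorenstein toric Fano variety of $\mathrm{Newt}(f)$. The anticanonical section $f-\lambda$ on $P\times\mathbb A^1$ vanishes along no boundary divisor. Its zero scheme is therefore the closure of the graph of $f$, and by adjunction $\omega$ generates its dualizing sheaf. On the normalization we get $\operatorname{div}\omega\le0$. By (3), this divisor is zero and all discrepancies are nonnegative. A $\mathbb Q$-factorial terminalization [BCHM, Corollary 1.4.3] is the required model.

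## 3. From exponential sums to Hodge numbers

From now on $p$ is a sufficiently large prime and $q$ is a power of $p$. Implied constants may depend on $p$ but not on $q$. Let $\psi_0$ be a nontrivial additive character of $\mathbb F_p$, extended to $\mathbb F_q$ by the trace.

Put $\mathcal K=K_0(\mathrm{Var}/\mathbb A^1_{\mathbb Q})[\mathbb L^{-1}]$. For $\beta=[V,w]$ and $\tau\in\mathbb F_q^\times$, let
$$S_\beta(\tau)=\sum_{x\in V(\mathbb F_q)}\psi_0(\tau w(x)).$$
Extend this linearly, with $\mathbb L\mapsto q$. The next lemma adapts Ito's method [I] to exponential sums.

**Lemma 3.**

(i) *If $\beta\in\mathcal K$ and $S_\beta=0$ for all large $p$ and all $q$, then $E(\beta)=0$.*

(ii) *Let $[V]_{st}$ be any class of the form (2), defined over $\mathbb Q$, with $\dim V=d$ and exponential sum $S(\tau)$. Let $P(q)=\sum_{2i>d}c_iq^i\in\mathbb Z[q]$. Assume that, for all large $p$:*

* *$S=S_\beta$ for one fixed $\beta\in\mathcal K$;*
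* *$\sum_{\tau\ne0}|S(\tau)-P(q)|^2=O(q^{d+1})$.*

*Then $E([V]_{st})-P(uv)-(uv)^dP(1/uv)$ is a homogeneous Laurent polynomial of degree $d$.*

*Proof.* Let $\mathcal R$ be the Grothendieck group of mixed lisse $\overline{\mathbb Q}_\ell$-sheaves on $\mathbb G_{m,\mathbb F_p}$. It is graded by weight and free over $\mathbb Z[\mathbb L^{\pm1}]$. Its elements are determined by their trace functions.

Let $V'$ be smooth and $w'\colon V'\to\mathbb A^1$ proper. The perverse sheaf $\mathcal P^k={}^pR^kw'_*\overline{\mathbb Q}_\ell$ is pure of weight $k$, and it is tame because $p$ is large. On $\mathbb G_m$, its Fourier transform is a shift of a lisse sheaf $\mathcal F^k$ that is pure of weight $k$ ([D], [L]). The trace function of $\sum(-1)^k\mathcal F^k$ is $S_{[V',w']}$. Such pairs generate $\mathcal K$ over $\mathbb Z[\mathbb L^{\pm1}]$, so every $\beta\in\mathcal K$ gives a class $\mathcal F(\beta)\in\mathcal R$.

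*Claim. If the weight $k$ part of $\mathcal F(\beta)$ vanishes for all large $p$, then the degree $k$ part of $E(\beta)$ vanishes.*

After multiplying by a power of $\mathbb L$, write $\beta=\sum n_s[V_s,w_s]$ with $V_s$ smooth and $w_s$ proper. The Fourier transform is an exact equivalence, so $\sum n_s\mathcal P^k_s$ is a combination of geometrically constant sheaves.

Fix a general $\lambda\in\mathbb Q$. By Artin vanishing, the relative cohomology $H^*(\mathbb A^1,\lambda;\mathcal P)$ of a perverse sheaf lisse at $\lambda$ is concentrated in degree $0$. The resulting exact functor kills constant sheaves and sends $\mathcal P_s^k$ to $H^k(V_s,V_{s,\lambda})$. By Chebotarev's theorem, the virtual Galois representation $\sum n_sH^k(V_s,V_{s,\lambda})$ is therefore zero. By the de Rham comparison theorem for pairs ([Be], [DN]), its Hodge–Tate multiplicities are the numbers $\sum n_sf^{i,k-i}(V_s,w_s)$. This proves the claim, and hence (i).

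In (ii), clearing denominators and applying (i) gives $E([V]_{st})=E(\beta)$.

Let $\sum m_a\mathcal G_a$ be the top weight part of $\mathcal F(\beta)-P(\mathbb L)$, of weight $k$, with the $\mathcal G_a$ distinct and irreducible. By Deligne's orthogonality relations, the Cesàro mean of $q^{-k-1}\sum_\tau|S(\tau)-P(q)|^2$ over $q=p,p^2,\dots$ is $\sum m_a^2$. So $k\le d$.

The duality $\mathcal G\mapsto[-1]^*\mathcal G^\vee$ inverts $\mathbb L$ and multiplies $\mathcal F([Z_J])$ by $\mathbb L^{|J|-d}$. It multiplies each fraction in the second form of (2) by $\mathbb L^{-1}$. Hence it multiplies $\mathcal F(\beta)$ by $\mathbb L^{-d}$. It follows that $\mathcal F(\beta)-P(\mathbb L)-\mathbb L^dP(\mathbb L^{-1})$ is pure of weight $d$. Now apply the claim. ∎

## 4. Reduction to a local integral

Let $K=\mathbb F_q((t))$, with valuation ring $\mathcal O$, maximal ideal $\mathfrak m$, and $\operatorname{vol}\mathcal O=1$. Put $\psi(\sum c_it^i)=\psi_0(c_0)$. Thus $\psi$ is trivial on $\mathfrak m$ but not on $\mathcal O$. For $0\ne s\in\mathcal O$, define
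$$S(s)=q^N\int_{|sf|\le1}\psi(sf)\,|\omega|.$$

Choose a smooth projective $\bar V\supset\mathbb T$ over $\mathbb Q$, with simple normal crossing boundary $\sum Z_j$, on which $f$ becomes a morphism to $\mathbb P^1$. Let $m_j\ge0$ be the pole order of $f$ along $Z_j$, and let $V$ be the preimage of $\mathbb A^1$.

Up to a null set, $\{|f|\le1\}=V(\mathcal O)$. A residue disc over $Z_J^\circ\subset V$ has volume $q^{-N}\prod_{j\in J}(q-1)/(q^{A_j}-1)$. So for $\tau\in\mathbb F_q^\times$, $S(\tau)$ is the exponential sum of $[V]_{st}$.

For a smooth polarized variety $M$ of dimension $d$, put
$$h_M(m)=(-1)^d\sum_i(-q)^i\chi(M,\Omega_M^i(m)),$$
$$P_M=\sum_{2i>d}h^{d-i,i}(M)q^i,\qquad B_M=\sum_{2i>d}b_{2i}(M)q^i.$$
For $M=X$ or $X'$, the Lefschetz theorem shows that $h^{i,j}(M)=0$ unless $i=j$ or $i+j=d$. Therefore
$$h_M(0)=P_M+(-1)^dB_M+O(q^{d/2}).\tag{4}$$

If $M'\subset M$ is a smooth divisor of degree $e$, then
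$$h_{M'}(m)=\int_{\mathcal O}\psi(-s)\,h_M(m+e\operatorname{val}s)\,ds=-\frac{h_M(m)}q+\frac{q-1}q\sum_{k\ge1}\frac{h_M(m+ke)}{q^k}.\tag{5}$$
Indeed, the right side multiplies the K-theory class by $-(1-L^{-1})/(1-qL^{-1})$, where $L=\mathcal O_M(e)$. The Koszul and conormal sequences give the same factor for the left side.

**Proposition 4.**

(a) *If $\operatorname{val}s=e\ge1$, then $S(s)=h_X(ed_0)$.*

(b) *There is $\beta\in\mathcal K$, independent of $q$, with $S(\tau)=S_\beta(\tau)$ for $\tau\in\mathbb F_q^\times$.*

(c) $\sum_{\tau\in\mathbb F_q^\times}|S(\tau)-P_X|^2=O(q^{N+1})$.

This is proved in §6. We first deduce Theorem 1 from it.

### Proof of part 1

For $e\ge0$ and $\lambda\in\mathbb F_q$, put
$$\mu_e(\lambda)=q^N\operatorname{vol}\{t^ef\in\lambda+\mathfrak m\},\qquad M_e=\sum_\lambda\mu_e(\lambda)=\mu_{e+1}(0).$$
The Fourier transform of $\mu_e$ at $\tau\ne0$ is $S(\tau t^e)$. So for $e\ge1$, (a) gives
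$$\mu_e(\lambda)=\mu_e(1)+\delta_{\lambda,0}\,h_X(ed_0),\qquad M_e=qM_{e-1}-(q-1)h_X(ed_0).$$
By (3), $M_e$ grows at most polynomially in $e$. The recursion then forces $M_e=(q-1)\sum_{k\ge1}q^{-k}h_X((e+k)d_0)$.

Let $h'(m)$ be the right side of (5) for $M=X$ and degree $d_0$. It is a polynomial in $m$ over $\mathbb Q(q)$, and it equals $h_{X'}(m)$ when $X'$ exists. We have shown that
$$M_0=h_X(0)+q\,h'(0),\qquad \mu_e(1)=h'(ed_0)\quad(e\ge1).\tag{6}$$

On the other hand, integration in monomial coordinates on $\bar V$ gives Denef's formula
$$\sum_{e\ge1}\mu_e(1)T^e=\sum_{J:\,J_\infty\ne\emptyset}\#\tilde Z_J^\circ(\mathbb F_q)\,(q-1)^{|J|-1}\prod_{j\in J}\frac{q^{-A_j}T^{m_j}}{1-q^{-A_j}T^{m_j}}.$$
Here $J_\infty=\{j\in J:m_j>0\}$, and $\tilde Z_J^\circ\to Z_J^\circ$ is the usual cyclic cover attached to $1/f$ [DL, §3]. Apply $-\lim_{T\to\infty}$ to both sides. Since $h'$ is a polynomial, (6) yields
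$$h'(0)=\sum_{J:\,J_\infty\ne\emptyset}\#\tilde Z_J^\circ(\mathbb F_q)\,(1-q)^{|J_\infty|-1}\prod_{j\in J\setminus J_\infty}\frac{q-1}{q^{A_j}-1}.$$
The right side counts the class obtained from (2) by replacing each stratum by its motivic nearby fibre at infinity.

Let $\mathsf e$ denote the Hodge–Deligne polynomial at $v=1$. The motivic nearby fibre realizes the limit mixed Hodge structure [DL, §3], so it has the same $\mathsf e$ as a general fibre. Also, $M_0$ is the point count of $[V]_{st}$. Clear denominators and apply Lemma 3(i) with zero potential. With $q$ replaced by $u$, we obtain
$$\mathsf e([V_\lambda]_{st})=h'(0),\qquad \mathsf e([V]_{st})=h_X(0)+u\,h'(0).\tag{7}$$

For a closed stratum $Z$ of $V$, the long exact sequence of the pair and Poincaré duality give
$$u^{\dim Z}E(Z,w)(u^{-1},1)=\mathsf e(Z)-u\,\mathsf e(Z_\lambda).$$
Substituting in (2) and using (7), we find $u^NE_{st}(f)(u^{-1},1)=h_X(0)$. This is part 1 at $v=1$.

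By (b), (c) and Lemma 3(ii), the difference of the two sides of part 1 is a homogeneous Laurent polynomial of degree $N$. It vanishes at $v=1$, so it is zero. ∎

### Proof of part 2

Fourier inversion gives
$$\mu_0(\lambda)=\frac{M_0-P_X}q+\delta_{\lambda,0}P_X+\frac1q\sum_{\tau\ne0}(S(\tau)-P_X)\psi_0(-\tau\lambda).\tag{8}$$
By (c) and Cauchy–Schwarz, the last term is $O(q^{N/2})$. Since $N\ge3$, we have $N/2\le N-3/2$ and $P_X=h^{1,N-1}(X)q^{N-1}+O(q^{N-2})$. Also $M_0=q^N+O(q^{N-1/2})$. Hence
$$\mu_0(\lambda)=\bigl(1+\delta_{\lambda,0}h^{1,N-1}(X)\bigr)q^{N-1}+O(q^{N-3/2}).$$

Now take $\lambda\in\overline{\mathbb Q}$ and reduce at a prime of large characteristic. Take $q$ such that all components of $V_\lambda$ are defined over $\mathbb F_q$. The number $\mu_0(\lambda)$ counts the points of $V_\lambda$ with the weights in (2). These weights are $1$ off $\operatorname{div}\omega$ and $O(1/q)$ on it. By Lang–Weil, $\mu_0(\lambda)=\rho_\lambda q^{N-1}+O(q^{N-3/2})$.

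This proves part 2 for algebraic $\lambda$. Transcendental values are general, so it holds for them too. ∎

### Proof of part 3

Take a general $\lambda\in\mathbb Q$. In the proof of Lemma 3 we saw that $\mathcal F(\beta)-P_X(\mathbb L)$ has weights at most $N$. Its constituents come from perverse sheaves lisse at $\lambda$, so none of them geometrically contains the sheaf with trace $\psi_0(\lambda\tau)$. By Deligne's theorem, the last term of (8) is $O(q^{(N-1)/2})$.

By Lefschetz, $B_X/q=B_{X'}+O(q^{(N-1)/2})$. Together with (4) and (6), this gives
$$\mu_0(\lambda)=h_{X'}(0)+\frac{h_X(0)-P_X}q+O(q^{(N-1)/2})=P_{X'}+O(q^{(N-1)/2}).$$

Next, (b) and Fourier inversion give $\mu_0(\lambda)=(M_0-\#\beta)/q+\#\beta_\lambda$, where $\beta_\lambda$ is the fibre of $\beta$. By (6), $M_0\in\mathbb Z[q]$. So Lemma 3(ii) applies to $[V_\lambda]_{st}$ with zero potential. The difference of the two sides of part 3 is therefore homogeneous of degree $N-1$. It vanishes at $v=1$ by (7) and Serre duality, so it is zero. ∎

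## 5. The integral for the Grassmannian

For $z\ne0$, let $U_z$ be the variety of sequences $(v_i)_{i\in\mathbb Z}$ in $r$-space, modulo $GL_r$, such that
$$v_{i+n}=(-1)^{r-1}z\,v_i,\qquad p_i:=\det(v_i,\dots,v_{i+r-1})\ne0\quad\text{for all }i.$$
It is the complement of the $n$ cyclic Plücker divisors in a Grassmannian. Let $\Omega$ be the standard volume form with simple poles along these divisors. Write
$$v_{i+r}=\sum_{k=1}^r\alpha_k(i)\,v_{i+r-k},\qquad W=\sum_{i=1}^n\alpha_1(i).$$

By Cramer's rule, $W$ is the Marsh–Rietsch superpotential. We use the following fact from [MR] (see also [RW, §10]). The variety $U_z$ contains an open torus with coordinates $x_{ij}$, on which the $\alpha_1(i)$ are the functions $\theta_i$ in some order and $\Omega=\pm\bigwedge dx_{ij}/x_{ij}$.

Define
$$\mathcal I(z)=\int_{U_z(K)\cap\{\text{all }\theta_i\in\mathcal O\}}\psi(W)\,|\Omega|,\qquad \mathrm{Kl}(\bar z)=\sum_{U_{\bar z}(\mathbb F_q)}\psi_0(W).$$
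The domain of integration has finite volume, by the convergence statement in §6.1.

**Theorem 5.** *Let $m=\operatorname{val}z$. If $m\ge1$, then $q^g\mathcal I(z)=h_G(m)$. If $m=0$, then $q^g\mathcal I(z)=\mathrm{Kl}(\bar z)=O(q^{g/2})$.*

### 5.1. Difference operators

We describe $U_z$ by difference operators, as in [MOST]. Let $\Lambda$ be the shift, $(\Lambda v)_i=v_{i+1}$, and put $D=\Lambda^r-\sum\alpha_k\Lambda^{r-k}$. Then $U_z$ is the closed set of monic operators of order $r$, with $n$-periodic coefficients, that right-divide $\Lambda^n-(-1)^{r-1}z$. Define $U_0$ by the same condition. The family is homogeneous if $\alpha_k$ has weight $k$ and $z$ has weight $n$.

We work with Laurent series in $\Lambda^{-1}$ with periodic coefficients. Write $Q_-$ for the negative part of $Q$. Let $\operatorname{Tr}Q$ be the sum of the $\Lambda^0$-coefficient over one period. It satisfies $\operatorname{Tr}QQ'=\operatorname{Tr}Q'Q$.

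Let $e_l$ be the indicator function of $l$ modulo $n$. For $0\le k<r$, put
$$\kappa_{k,l}=\operatorname{Tr}(e_l\Lambda^kD^{-1}\Lambda D).$$
This is an integral polynomial of weight $k+1$ in the coefficients of $D$.

Suppose $\alpha_{k+1}$ is the first nonconstant coefficient of $D$. Then $D^{-1}\Lambda D-\Lambda=D^{-1}[\Lambda,D]$ has order exactly $-k$, so some $\kappa_{k,l}\ne0$. An operator in $U_z$ with constant coefficients is an ordinary polynomial divisor of $\Lambda^n-(-1)^{r-1}z$. Hence, over any field:

(†) *The $\kappa_{k,l}$ have finitely many common zeros on $U_z$. On $U_0$ their only common zero is $\Lambda^r$.*

Consider the transformation $v'=(1+\epsilon e_l\Lambda^k)v$ for small $\epsilon$. Put $Q=\epsilon De_l\Lambda^kD^{-1}$, and let $B$ solve $B=-(Q+BQ)_-$. Then $C=(1+B)(1+Q)$ has no negative part. The operator
$$D'=(1+B)D=CD(1+\epsilon e_l\Lambda^k)^{-1}$$
is a monic polynomial of order $r$, because $(e_l\Lambda^k)^2=0$ for $0<k<n$. It kills $v'$, so it is the operator attached to $v'$. Comparing coefficients of $\Lambda^{r-1}$ gives
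$$W(D')-W(D)=-\operatorname{Tr}(B\Lambda)=\epsilon\,\kappa_{k,l}+\operatorname{Tr}(BQ\Lambda).\tag{9}$$

### 5.2. Non-integral operators contribute zero

Let $0\ne z\in\mathcal O$, and let $D\in U_z(K)$ satisfy $R:=\max|\alpha_k(i)|^{1/k}>1$. Rescale $D$ over an extension of $K$ so that $R$ becomes $1$, and reduce. This gives a point of $U_0$ other than $\Lambda^r$. By (†), some $|\kappa_{k,l}|$ equals $R^{k+1}$.

Partition the locus $R>1$ according to $R$ and the first such pair $(k,l)$. On each piece, consider the compact group of transformations $1+\epsilon e_l\Lambda^k$ with $|\epsilon|\le R^{-k-1}$.

Use the submultiplicative norm $\|\sum c_j\Lambda^j\|=\sup|c_j|R^j$. We have $\|D^{\pm1}\|=R^{\pm r}$, so $\|Q\|\le R^{-1}$. Thus $B$ exists by contraction, and $\|B\|\le R^{-1}$. Consequently $\|D'-D\|\le R^{r-1}$, so the group preserves the piece and the conditions $\theta_i\in\mathcal O$. Also $|\operatorname{Tr}(BQ\Lambda)|\le R^{-1}$, so (9) gives
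$$\psi(W(D'))=\psi(W(D))\,\psi(\epsilon\kappa_{k,l}).$$

The group also preserves $|\Omega|$. It acts on the Grassmannian by linear maps of unit determinant, so it suffices to check that $|p_i'|=|p_i|$. By the recurrence, in the basis $v_i,\dots,v_{i+r-1}$ the coefficient of $v_{i+b}$ in $v_{i+a}$ has absolute value at most $R^{a-b}$. So the coefficient of $v_{i+b}$ in $v'_{i+a}-v_{i+a}$ has absolute value at most $R^{a-b-1}$. Expanding the determinant gives $p_i'/p_i\in1+\mathfrak m$.

Since $\epsilon\kappa_{k,l}$ is uniformly distributed on $\mathcal O$, every orbit contributes zero. Thus $\mathcal I(z)$ is the integral over the set where all $\alpha_k(i)$ lie in $\mathcal O$.

If $m=0$, this set consists of the $\mathcal O$-points of the smooth scheme $U_z$, on which $\Omega$ is nowhere zero. Hence $q^g\mathcal I(z)=\mathrm{Kl}(\bar z)$.

### 5.3. The bound on Kl

This bound also follows from the theory of Kloosterman sheaves ([HNY], [LT]). Here is a direct proof.

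Work over $\mathbb C$. Differentiating the transformations of §5.1 gives polynomial vector fields $\partial_{k,l}$ of weight $k$, tangent to $U_1$, with $\partial_{k,l}W=\kappa_{k,l}$. Let $R$ be a smooth weighted norm. By (†) and compactness, $\sum R^{-2k}|\kappa_{k,l}|^2\ge\delta R^2$ on $U_1$ for some $\delta>0$ and all large $R$. So the field
$$\partial=\frac{\sum R^{-2k}\,\overline{\kappa_{k,l}}\,\partial_{k,l}}{\sum R^{-2k}|\kappa_{k,l}|^2}$$
satisfies $\partial W=1$ and $\partial R=O(1)$ near infinity.

The resulting flows do not escape in finite time, so $W$ has no vanishing cycles at infinity. Its critical points are isolated, by (†). Morse theory, as in [Br], then gives $H^k(U_1,W^{-1}(\lambda))=0$ for $k\ne g$ and general $\lambda$.

Equivalently, ${}^pR^kW_*\mathbb Q$ is constant for $k\ne g$. By duality the same holds for $W_!$, and it persists in large characteristic. Hence $H^k_c(U_1,\mathcal L_{\psi_0}(\tau W))=0$ for $k\ne g$ and $\tau\ne0$, and its dimension for $k=g$ is bounded.

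The substitution $v_i\mapsto\tau^iv_i$ gives
$$(U_{\tau^nz},W)\cong(U_z,\tau W).\tag{10}$$
So the vanishing holds for every $(U_{\bar z},W)$. Deligne's theorem gives $\mathrm{Kl}(\bar z)=O(q^{g/2})$.

### 5.4. Chains of lattices

Now let $m\ge1$, and let $L_i$ be the lattice spanned by $v_i,\dots,v_{i+r-1}$. The operator $D$ is integral exactly when $L_{i+1}\subset L_i$ for all $i$. Normalizing $L_1$, we obtain a chain
$$\mathcal O^r=L_1\supset L_2\supset\dots\supset L_{n+1}=t^mL_1$$
with cyclic quotients.

We have $\operatorname{vol}L_i=|p_i|$, and $\operatorname{vol}GL_r(\mathcal O)=\varphi:=\prod_{k=1}^r(1-q^{-k})$. The product $p_1\cdots p_n$ is $\pm z^{\binom r2}$ times the product of the cyclic Plücker coordinates. Therefore
$$\mathcal I(z)=\frac{q^{-m\binom r2}}{\varphi}\sum_{L_\bullet}\mathbb E(L_\bullet).\tag{11}$$
Here $\mathbb E(L_\bullet)$ is an average over $(v_1,\dots,v_n)\in\prod L_i$. The function averaged is $\psi(W)$ if every $v_i,\dots,v_{i+r-1}$ is a basis of $L_i$, and $0$ otherwise.

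Put $\bar L_i=L_i/tL_i$. The images of the $\bar L_j$ for $j\ge i$ form a complete flag $F_i$ in $\bar L_i$. Let $k_i$ be the length of $L_i/L_{i+1}$, and call $i$ a *jump* if $k_i>0$. At a jump, the kernel of $\bar L_{i+1}\to\bar L_i$ is a line. Let $\nu_i$ be the dimension of the smallest member of $F_{i+1}$ containing it. Let $s$ be the number of jumps in one period, and put
$$\ell=r(n-s)+\sum_{\text{jumps}}(\nu_i-1).$$

**Lemma 6.** $\mathbb E(L_\bullet)=(1-q^{-1})^s(-q)^{-\ell}$.

*Proof.* The affine permutations below are those of [KLS], and the function $\Psi$ is modelled on [HNY].

The integrand depends only on the classes $\bar v_i\in\bar L_i$. It vanishes unless $v_i$ generates $L_i/L_{i+1}$ at every jump. This event has probability $(1-q^{-1})^s$, and we condition on it.

Let $\mathcal H$ be the space of series $\sum_{j\gg-\infty}c_j\mathbf e_j$ over $\mathbb F_q$, and let $\mathcal H_i$ be the subspace with $j\ge i$. The map $\mathcal H_i\to\bar L_i$, $\mathbf e_j\mapsto v_j$, is onto. Its kernels $\mathfrak a_i$ form an $n$-periodic complete flag, that is, a point of the affine flag variety of $GL_n$.

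Any two generating systems are related by $\bar v_i'=c_i\bar v_i+\sum_{j>i}c_{ij}\bar v_j$ with $c_i\ne0$. So the Iwahori group stabilizing $(\mathcal H_i)$ acts transitively on them, and $\mathfrak a$ is uniformly distributed on one Schubert cell. This cell contains a coordinate flag $\mathfrak a_i=\langle\mathbf e_{\pi(k)}:k\ge i\rangle$, where $\pi$ is an affine permutation with $\pi(i)\ge i$.

For this flag, $\bar L_i$ has basis $\{\mathbf e_j:\pi^{-1}(j)<i\le j\}$. Count the $j>\pi(i)$ with $\pi^{-1}(j)<i$.

* If $i$ is not a jump, then $\pi(i)=i$, and the count is $r$.
* If $i$ is a jump, the kernel line is spanned by $\mathbf e_{\pi(i)}$, and the count is $\nu_i-1$.

So $\pi$ has length $\ell$, and the cell has $q^\ell$ points.

Call a flag $\mathfrak a$ *transversal* if $\mathcal H=\mathfrak a_i\oplus\langle\mathbf e_j:j<i+r\rangle$ for all $i$. In that case $\mathfrak a_i$ contains a unique vector
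$$D_i=\mathbf e_{i+r}-\vartheta_i\mathbf e_{i+r-1}+(\text{terms of lower index}).$$
Put $\Psi(\mathfrak a)=\psi_0(\vartheta_1+\dots+\vartheta_n)$ for transversal flags, and $\Psi(\mathfrak a)=0$ otherwise. On our cell, $\Psi$ is the integrand.

Consider the projective line of flags obtained by varying only $\mathfrak a_i$ and its periodic translates. Suppose it contains a transversal flag. Its points are then $\mathfrak a_{i+1}+\langle D_i+cD_{i-1}\rangle$ for $c\in\mathbb F_q$, and $\mathfrak a_{i+1}+\langle D_{i-1}\rangle$. The former are transversal, with $\vartheta_i$ replaced by $\vartheta_i-c$ and the other $\vartheta_j$ unchanged. The last is not transversal. Hence $\Psi$ sums to zero on every such line.

At the flag $(\mathcal H_{i+r})_i$, of length zero, $\Psi=1$. By induction on length, the sum of $\Psi$ over a cell of length $\ell$ is $(-1)^\ell$. Dividing by $q^\ell$ proves the lemma. ∎

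### 5.5. A functional equation

Call $(k_i,\nu_i)_i$ the *type* of the chain. For each type, put
$$\mathsf V(q)=\frac{q^{-m\binom r2}}\varphi\,(1-q^{-1})^s\cdot\#\{\text{chains of this type}\}.$$

**Lemma 7.** *$\mathsf V$ is a rational function of $q$, and $\mathsf V(q^{-1})=(-q)^{g-\ell}\,\mathsf V(q)$.*

*Proof.* The pairs $C_i=(L_i,F_i)$ are points of the affine flag variety of $GL_r(K)$. The flag $F_i$ consists of $\bar L_i$ and the images of the members of $F_{i+1}$. Conversely, this rule and periodicity determine all the $F_i$.

Fix $C_{i+1}$. At a jump, $L_i=L_{i+1}+t^{-k_i}\mathcal Oe$ for a primitive vector $e$, whose reduction spans the kernel line. These lattices are parametrized by $\mathbb P^{r-1}(\mathcal O/t^{k_i})$. Those with given $\nu_i$ form one orbit of the stabilizer of $C_{i+1}$, of size $q^{\nu_i-1+(k_i-1)(r-1)}$.

Prescribing the type therefore means prescribing the relative position $x_i$ of each pair $(C_{i+1},C_i)$ in the extended affine Weyl group. Since $\sum k_i=mr$, the total length of the $x_i$ is
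$$\ell'=\sum_{\text{jumps}}(\nu_i-1)+(r-1)(mr-s).$$

For fixed $F_1$, the number of chains is the coefficient $\mathsf n(q)\in\mathbb Z[q]$ of the length zero element $T_{t^{-m}}$ in the Iwahori–Hecke product $T_{x_n}\cdots T_{x_1}$. The Hecke algebra has the involution $q\mapsto q^{-1}$, $T_x\mapsto(-q)^{-\ell(x)}T_x$. It shows that $\mathsf n(q^{-1})=(-q)^{-\ell'}\mathsf n(q)$.

There are $q^{\binom r2}\varphi/(1-q^{-1})^r$ choices of $F_1$, so
$$\mathsf V(q)=q^{-(m-1)\binom r2}(1-q^{-1})^{s-r}\,\mathsf n(q).$$
Replacing $q$ by $q^{-1}$ multiplies this by $-q$ raised to the power
$$(m-1)r(r-1)+s-r-\ell'=rs-r^2-\sum_{\text{jumps}}(\nu_i-1)=g-\ell.\qquad∎$$

It remains to sum over types. We use three facts about Hall–Littlewood polynomials from [M, Chapter III, §§2–4].

* The map $u_\lambda\mapsto q^{-n(\lambda)}P_\lambda(x;q^{-1})$ is a ring homomorphism from the Hall algebra of finite $\mathcal O$-modules.
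* The Cauchy identity gives $\bigl(1+(1-y)\sum_{k\ge1}P_{(k)}(x;y)\bigr)^n=\sum_\lambda b_\lambda(y)P_\lambda(1^n;y)P_\lambda(x;y)$.
* For $\lambda=(m^r)$, one has $n(\lambda)=m\binom r2$ and $b_\lambda(q^{-1})=\varphi$.

Comparing coefficients of $P_{(m^r)}$ gives $\sum_{\text{types}}\mathsf V(q)=P_{(m^r)}(1^n;q^{-1})$. This holds for infinitely many $q$, so it is an identity of rational functions. By (11) and Lemmas 6 and 7,
$$\mathcal I(z)=\sum(-q)^{-\ell}\,\mathsf V(q)=(-q)^{-g}\sum\mathsf V(q^{-1})=(-q)^{-g}P_{(m^r)}(1^n;q).$$

Finally, by [M, III (2.2)],
$$P_{(m^r)}(x;q)=\sum_{|J|=r}\ \prod_{i\in J}x_i^m\prod_{i\in J,\ j\notin J}\frac{1-qx_j/x_i}{1-x_j/x_i}.$$
This is the Atiyah–Bott formula for $\sum_i(-q)^i\chi(G,\Omega_G^i(m))$; compare [MNS]. Theorem 5 follows. ∎

## 6. Proof of Proposition 4

### 6.1. Mellin transforms

Let $f_\zeta$ be $f$ with $F$ replaced by $\zeta F$, and put $\mathcal J(\zeta)=\int_{|f_\zeta|\le1}\psi(f_\zeta)|\omega|$. Rescaling the $y_i$ with $i\in\Pi_0\setminus1$ by $s$ turns $f_{s^{d_0}\zeta}$ into $sf_\zeta$. Hence
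$$S(s)=q^N\mathcal J(s^{d_0}).$$
Since $p\nmid d_0$, the same rescaling shows that $\mathcal J$ is invariant under $1+\mathfrak m$. So is $\mathcal I$, because $z$ occurs only as a factor of one $\theta_i$.

Let $\xi$ be a character of $K^\times/(1+\mathfrak m)$ with $|\xi|=|\cdot|^\sigma$, where $\sigma>0$ is small. Write $\xi=(\eta,T)$, with $\eta=\xi|_{\mathbb F_q^\times}$ and $T=\xi(t)$. Put $d^\times x=dx/|x|$ and $\gamma(\xi)=\int_{\mathcal O}\psi(x)\xi(x)\,d^\times x$. Direct summation gives
$$\gamma(1,T)=-\frac1q\cdot\frac{1-qT}{1-T},\qquad \gamma(\eta,T)=\frac1q\sum_{x\ne0}\psi_0(x)\eta(x)\quad(\eta\ne1),$$
and
$$\gamma(\xi)^{-1}=q\int_{\mathcal O}\psi(-s)\,\xi(s)^{-1}ds.\tag{12}$$

For $P=\Phi$ or $H_j$, let $M_P(\xi)$ be the integral of $\xi(P)^{-1}$ over the corresponding torus. It converges absolutely for small $\sigma>0$. Indeed, on a log resolution with good reduction the condition is $A(Z)-\sigma\operatorname{ord}_ZP>0$ for each divisor $Z$, and this follows from (3).

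Consider the integral
$$\int_{|\sum\theta_i|\le1}\psi\Bigl(\sum\theta_i\Bigr)\prod\xi(\theta_i)^{a_i}\,d^\times\theta_i,\qquad i\in\Pi_j.\tag{13}$$
In the coordinates $\sum\theta_i$ and $[\theta_i]$, it equals $\gamma(\xi^{d_j})M_{H_j}(\xi)$, and it converges absolutely. It also equals $\prod_{i\in\Pi_j}\gamma(\xi^{a_i})$. This is because the region where some $|\theta_i|>1$ contributes zero, as one sees by translating the first such $\theta_i$ by $\mathcal O$.

In $\hat{\mathcal J}(\xi)=\int\mathcal J(\zeta)\xi(\zeta)\,d^\times\zeta$, replace the variable $\zeta$ by the last summand of $f_\zeta$. The result is $M_\Phi\prod_{j\ge1}M_{H_j}$ times the integral (13) for $j=0$. Thus
$$\hat{\mathcal J}(\xi)=M_\Phi(\xi)\,\frac{\prod_{i=1}^n\gamma(\xi^{a_i})}{\prod_{j=1}^c\gamma(\xi^{d_j})}.\tag{14}$$

In case (G), the coordinates $(b,\theta)$ likewise give $\hat{\mathcal I}=M_\Phi\gamma^n$, with absolute convergence. The volume of the domain of $\mathcal I(z)$ depends only on $|z|$, so this convergence shows that it is finite.

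### 6.2. Case (G)

By (12), (14) and Mellin inversion,
$$q^N\mathcal J(\zeta)=\int_{\mathcal O^c}\psi\Bigl(-\sum s_j\Bigr)\,q^g\mathcal I\Bigl(\zeta\prod s_j^{d_j}\Bigr)\,ds.$$
If $\operatorname{val}\zeta\ge1$, Theorem 5 and (5) show that this equals $h_X(\operatorname{val}\zeta)$. This is (a).

If $\zeta\in\mathbb F_q^\times$, only the region where all $s_j$ are units behaves differently. We get
$$q^N\mathcal J(\zeta)=h_X(0)-(-q)^{-c}h_G(0)+q^{-c}\sum_{s_j\in\mathbb F_q^\times}\psi_0\Bigl(-\sum s_j\Bigr)\mathrm{Kl}\Bigl(\zeta\prod s_j^{d_j}\Bigr).\tag{15}$$
Put $\zeta=\tau^{d_0}$ and replace $s_j$ by $\tau s_j$. By (10), the sum becomes the exponential sum of $\tau(W-\sum s_j)$ on a fixed variety over $\mathbb Q$. This proves (b).

By Lefschetz, $(-q)^{-c}h_G(0)=(-1)^NB_X+O(q^{N/2})$. By (4), the first two terms of (15) therefore equal $P_X+O(q^{N/2})$.

Each summation over $s_j$ is a convolution operator on functions on $\mathbb F_q^\times$. Its eigenvalues are Gauss sums, so its norm is at most $q^{1/2}$. The last term of (15) thus has squared $\ell^2$-norm at most $q^{-c}\sum|\mathrm{Kl}|^2=O(q^{N+1})$. The map $\tau\mapsto\tau^{d_0}$ is at most $d_0$-to-one, so (c) follows.

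### 6.3. Case (W)

Here $M_\Phi=1$. The variety $X$ misses the singular locus of the ambient space, and for every $k\ge2$,
$$\#\{i:k\mid a_i\}\le\#\{j\ge1:k\mid d_j\};\tag{16}$$
see [PS26, §§2–3].

For fixed $\eta$, the function (14) is rational in $T$ and regular for $1<|T|\le\infty$. On $|T|=1$, the factor $\gamma(\xi^a)$ has no zeros, and it has a simple pole exactly where $\xi^a=1$. By (16), the only pole of $\hat{\mathcal J}$ with $|T|=1$ is at $\xi=1$.

Put
$$R(T)=\prod_i\frac{1-qT^{a_i}}{1-T^{a_i}}\prod_{j\ge1}\frac{1-T^{d_j}}{1-qT^{d_j}},$$
so that $\hat{\mathcal J}(1,T)=(-q)^{-N-1}R(T)$. We have $[\Omega_X]=\sum[\mathcal O(-a_i)]-1-\sum[\mathcal O(-d_j)]$ and $\deg X=\prod_{j\ge1}d_j/\prod a_i$. Riemann–Roch then gives
$$-\operatorname{Res}_{T=1}R(T)\,T^{-e-1}dT=(1-q)(-1)^Nh_X(e).$$

For $\zeta_0\in\mathbb F_q^\times$, Mellin inversion reads
$$\mathcal J(t^e\zeta_0)=\frac q{q-1}\sum_\eta\eta(\zeta_0)^{-1}\oint_{|T|=q^{-\sigma}}\hat{\mathcal J}(\eta,T)\,\frac{dT}{2\pi i\,T^{e+1}}.$$
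Move the contour to infinity. For $e\ge0$ this gives
$$q^N\mathcal J(t^e\zeta_0)=h_X(e)+\delta_{e,0}\,\frac{q^{N+1}}{q-1}\sum_\eta\eta(\zeta_0)^{-1}\hat{\mathcal J}(\eta,\infty).\tag{17}$$
This proves (a).

For every $\eta$, including the trivial one,
$$\gamma(\eta,\infty)=\frac1q\sum_{x\ne0}(\psi_0(x)-1)\eta(x),\qquad \gamma(\eta,\infty)^{-1}=\sum_{s\ne0}\psi_0(-s)\eta(s)^{-1}.$$
So for $e=0$ the last term of (17) is
$$q^{-c}\sum_{\prod\theta_i^{a_i}=\zeta_0\prod s_j^{d_j}}\psi_0\Bigl(-\sum s_j\Bigr)\prod_i(\psi_0(\theta_i)-1),$$
where all variables lie in $\mathbb F_q^\times$. Put $\zeta_0=\tau^{d_0}$, rescale all variables by $\tau$, and expand the product. This proves (b).

In (17), the trivial character contributes
$$\frac{(-q)^{N+1}}{q-1}=-(-1)^NB_X+O(q^{N/2}).$$
Together with $h_X(0)$, this is $P_X+O(q^{N/2})$ by (4).

For $\eta\ne1$, the number $|\gamma(\eta^a,\infty)|$ is $1$ if $\eta^a=1$, and $q^{-1/2}$ otherwise. So (16) gives $|\hat{\mathcal J}(\eta,\infty)|\le q^{-(N+1)/2}$. Parseval's identity on $\mathbb F_q^\times$ now gives (c).

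This completes the proofs of Proposition 4 and Theorem 1. ∎
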